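\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\R}{\mathcal R}
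\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\scl}{\mathrm{sc}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Vect}{\mathrm{Vect}}

\title{Automorphisms of matrix limits and higher twists\\
Acyclic intertwining, algebraic $K$-theory, and the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-2em}
\begin{abstract}
Let $A$ be a simple ultramatricial algebra over a field $F$, not isomorphic
to $M_d(F)$ for any $1\le d\le\infty$. We prove that the classifying space
of the discrete group $\Aut(A)$ maps acyclically to the classifying space
of the $K(F)$-module automorphisms of the spectrum $K(A)$ that preserve
order and unit, or order and scale if there is no unit. The same holds for
the tail relation of a simple Bratteli diagram, with the sphere spectrum in
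place of $K(F)$. This lifts the theorems of Elliott and Krieger from
dimension groups to classifying spaces.

One consequence is a Dadarlat--Pennig theorem for algebraic $K$-theory and
for stable cohomotopy. The plus construction of
$B\Aut(M_{l^\infty}(F)\otimes M_\infty(F))$ classifies the positive twists
of $K(F)[1/l]$, and that of a group of Cantor set homeomorphisms modulo
inner ones classifies oriented spherical fibrations away from $l$. For
$(k,l)=1$ the homotopy groups of $B\Aut(M_k\otimes M_{l^\infty}(F))^+$ are
$K_*(F;\Z/k)$. The main tool is a homological form of Elliott's
intertwining argument, valid in any $\infty$-category.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A bundle of matrix algebras twists complex $K$-theory by a class of degree
three. A general twist of a ring spectrum $K$ is a map to $BGL_1(K)$
\cite{ABGHR}, and one would like such maps to come from bundles of algebras
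as well. Dadarlat and Pennig achieved this for topological $K$-theory
\cite{DP,DPU}. For the UHF $C^*$-algebra $\overline M_{l^\infty}$ their
theorem reads
\begin{equation}\label{eq:DP}
 B\Aut(\overline M_{l^\infty}\otimes\mathbb K)\simeq BGL_1^{\pos}(KU[1/l]),
\end{equation}
where the superscript selects the components of positive units. Ershov
found a unital form with a finite-dimensional model
\cite[Theorems~3.1 and~16.1]{E1}. For $k$ coprime to $l$ he proved
\begin{equation}\label{eq:Ershov}
 |N\C_{k,l}|\simeq B\Aut(M_k\otimes\overline M_{l^\infty})\simeq Y_k/\!/U .
\end{equation}
Here $\C_{k,l}$ is the category of the algebras $M_{kl^n}$ and their unital
embeddings, and $Y_k/\!/U$ classifies oriented $KU[1/l]$-lines with a
section of rank $k$.

The two outer terms of~\eqref{eq:Ershov} make sense for other cohomology
theories. Ershov identified them for finite sets and the sphere spectrum
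\cite[Theorem~18.2]{E1}, and for matrices over a field $F$ and the
algebraic $K$-theory spectrum $K(F)$ \cite[Theorem~10.1]{E2}. Those
comparisons lack the middle term, which is the one that classifies actual
bundles. The topological proofs use the contractibility of
$\Aut(\overline M_{l^\infty})$. Over a field the automorphism group is an
uncountable discrete group, and its classifying space is aspherical.

This group still sees some $K$-theory. Let $D_F=\bigcup_nM_{kl^n}(F)$. An
automorphism of $D_F$ acts on $M_k(F)$ as conjugation by some
$g\in GL_{kl^n}(F)$. The matrix $g$ is unique up to a factor $1_k\otimes h$.
Thus $(\det g)^{1/l^n}$ is well defined in
$F^\times/F^{\times k}=K_1(F;\Z/k)$. We show that the whole $K$-theory
spectrum is present in this way, that it accounts for all of the homology
of the group, and that no tensor decomposition of the algebra is needed.

\paragraph{Main results.}
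An algebra is \emph{ultramatricial} if it is the union of an increasing
sequence of finite products of matrix algebras over $F$. Elliott classified
these algebras by their scaled ordered $K_0$-groups and lifted every
automorphism of this invariant \cite{Elliott}. Krieger did the same for
tail relations of Bratteli diagrams \cite{Krieger}. We replace $K_0$ by the
spectrum. For every simple unital ultramatricial algebra of infinite
dimension, the map
\[
 B\Aut(A)\longrightarrow B\Aut^{\pos}_{K(F)}\bigl(K(A),[A]\bigr)
\]
is acyclic (Theorem~\ref{thm:main}). The target is therefore a plus
construction of the source. There is a parallel statement without a unit,
and both statements hold for tail relations over the sphere spectrum
$\mathbb S$. They are cases of one theorem for an arbitrary semiring of
multiplicities (Theorem~\ref{thm:modules}).

Section~\ref{sec:twists} derives the counterparts of~\eqref{eq:DP}:
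\[
 B\Aut\bigl(M_{l^\infty}(F)\otimes M_\infty(F)\bigr)^+
      \simeq BGL_1^{\pos}\bigl(K(F)[1/l]\bigr),\qquad
 B\Out(T_{1,l})^+\simeq BSG[1/l].
\]
Here $T_{1,l}$ is the tail relation on sequences in $l$ letters, and $BSG$
classifies oriented stable spherical fibrations. It also supplies the
missing middle term of~\eqref{eq:Ershov}. In particular
\[
 \pi_iB\Aut(D_F)^+\cong K_i(F;\Z/k)\qquad(i\ge1),
\]
and for $F=\mathbb C$ this plus construction is the topological classifying
space in~\eqref{eq:Ershov}. With no prime inverted, the space of all
oriented twists of $K(F)$ is a retract of $B\Aut(A)^+$ for the Fibonacci
algebra $A$.

\paragraph{Proof strategy.}
In the Morita category, maps from a finite stage into $A$ form classifying
spaces of linear groups. Passing to $K$-theory applies the plus
construction to them. This does not settle the problem. The plus
construction does not commute with inverse limits, and an endomorphism of
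$A$ that is invertible in $K$-theory need not be onto.

We run Elliott's intertwining over a parameter space instead. A family over
a finite complex $X$ is presented by a cocycle of noninvertible maps between
finite stages. This is the idea of Ershov's lax algebra bundles \cite{E1},
with each patch now repeated infinitely often. We build such a cocycle over
a larger complex $Z$ in which the homology of $X$ dies, and pass to the
limit. Infinitely many extension problems must be solved on the same $Z$.
So we need null-homologies whose shape is fixed in advance. We obtain them
by combining two group completions, one for direct sum and one for tensor
product.

\paragraph{Relation to earlier work.}
Thomsen and Nistor computed homotopy groups of point-norm automorphism
groups of UHF and AF algebras \cite{Thomsen,Nistor}. Kishimoto and Kumjian
attached Ext classes to approximately inner automorphisms \cite{KK}, and
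Proposition~\ref{prop:homotopy} contains an invariant of the same form. Li
expressed the homology of topological full groups through $K$-theory spectra
\cite{Li}. In our setting these are the groups of inner automorphisms. Ji
and Yang \cite{JY} and Ludewig \cite{Ludewig} study automorphisms of
infinite tensor products with controlled propagation, after stabilizing by
further tensor factors. Our groups are full automorphism groups and are not
stabilized. The special case that $\Aut(M_{l^\infty}(F))$ is acyclic is
close in spirit to the acyclicity theorems proved by infinite repetition in
\cite{Wagoner,HM}.

Two auxiliary lemmas have known versions, and we claim no novelty for them.
Lemma~\ref{lem:products} corresponds to the theorems of Carlsson and of
Kasprowski and Winges on the $K$-theory of infinite products
\cite{Carlsson,KW}. Lemma~\ref{lem:multiplicative} goes back to Tornehave,
May and Weibel \cite{May,Weibel}; see also \cite{RY} and
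\cite[Section~18]{E1}. We prove both in the generality required here.

\paragraph{Scope and organization.}
Our comparisons are homological, and they concern algebraic unions rather
than $C^*$-completions. Sections~\ref{sec:prelim} and~\ref{sec:conventions}
set up the objects and state the theorems. Section~\ref{sec:intertwining}
proves the intertwining theorem. Sections~\ref{sec:products}
and~\ref{sec:replication} verify its hypothesis.
Section~\ref{sec:comparison} completes the proof and extends it to algebras
with ideals and to commutative ground rings. Section~\ref{sec:twists}
contains the computations.

\section{Preliminaries: Bratteli diagrams and their modules}\label{sec:prelim}

\subsection{Algebras and tail relations}

A \emph{diagram} consists of matrices $m_n:\Z^{r_n}\to\Z^{r_{n+1}}$ with
nonnegative entries and no zero column, and of vectors $u_n\in\Z^{r_n}$ with
positive entries, such that
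\[
 w_n:=u_{n+1}-m_nu_n\ge0 .
\]
It is \emph{unital} if all $w_n$ vanish, and \emph{nonunital} if infinitely
many are nonzero. After deleting finitely many levels, one of these cases
holds. The dimension group is $G=\colim\Z^{r_n}$, with cone
$G^+=\colim\mathbb N_0^{r_n}$ and scale $\bigcup_n[0,u_n]$. In the unital
case the $u_n$ define one class $u$. A nonunital diagram has a
\emph{unitalization}, with vectors $(u_n,1)$ and maps
$(x,t)\mapsto(m_nx+tw_n,t)$.

Call a diagram \emph{simple} if, for each $n$, the least entry of
$m_{n'}\cdots m_n$ tends to infinity with $n'$. Call it \emph{diffuse} if
the least nonzero entry does.

A diagram defines an algebra $A=\bigcup A_n$ with
$A_n=\prod_jM_{u_{n,j}}(F)$. Automorphisms are $F$-linear. We write
$M_\infty(F)$ for the algebra of finitary matrices.

\begin{lemma}\label{lem:simple}
A simple ultramatricial algebra that is not isomorphic to any $M_d(F)$,
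$1\le d\le\infty$, comes from a simple diagram.
\end{lemma}
\begin{proof}
Let $B\subset A$ be a nonzero product of matrix algebras with minimal
central idempotents $z_j$, and let $S\subset A$ be finite. By simplicity
there is a finite stage $C\supset B$ with $B\cup S\subset Cz_jC$ for all
$j$. The ideals $Cz_jC$ coincide, and $B$ embeds in this ideal with all
multiplicities positive. By iteration we may take every $m_n$ strictly
positive. The least entry of a product then grows without bound, unless
eventually $r_n=1$ and $m_n=(1)$. That case gives the excluded algebras.
\end{proof}

A unital diagram also has a compact space of infinite paths, where
$u_{0,j}$ initial edges end at the $j$th vertex of level zero. Let $I_n$ be
the inverse monoid of partial homeomorphisms that exchange initial segments
with a common endpoint at level $n$. It is the product over $j$ of the
monoids of partial bijections of $u_{n,j}$ points. The union
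$I=\bigcup I_n$ consists of the compact open bisections of the \emph{tail
relation} $T$. The group $\Aut(T)$ consists of the homeomorphisms that
normalize $I$. For a nonunital diagram, $\Aut(T)$ is the stabilizer of the
added path in the automorphism group of the unitalization.

\subsection{Modules over a rig space}

A \emph{rig space} will mean an $E_\infty$-semiring $\R$ in the sense of
\cite{GGN}, with $\pi_0\R=\mathbb N_0$ and with contractible component of
rank zero. Write $K=\R^{\gp}$ for its additive group completion. The main
examples are
\[
 \Vect_F=\coprod_dBGL_d(F),\quad K=K(F),\qquad\qquad
 \Fin=\coprod_dB\Sigma_d,\quad K=\mathbb S .
\]
Modules over $\R$ are taken in $E_\infty$-monoids. Their finite sums are
products. Limits and sifted colimits are computed on underlying spaces.
Group completion is a colimit-preserving functor from $\R$-modules to
$K$-modules \cite{GGN}.

Since $\Map(\R^r,Q)=Q^r$, a map $\R^r\to\R^{r'}$ is determined up to
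homotopy by a nonnegative integer matrix. A diagram thus gives modules
\[
 P=\colim_n\R^{r_n},\qquad M=P^{\gp}=\colim_nK^{r_n},
\]
with $\pi_0P=G^+$ and $\pi_iM=G\otimes\pi_iK$. In the unital case $P$ has a
point $u$. In the nonunital case the unitalization gives a pointed module
$(\widetilde P,\tilde u)$ with an augmentation to $(\R,1)$.

\begin{lemma}[Matrix units]\label{lem:units}
For a unital diagram, $\Aut_\R(P,u)$ is equivalent to the discrete group
$\Aut(A)$ if $\R=\Vect_F$, and to $\Aut(T)$ if $\R=\Fin$. For a nonunital
diagram the same is true of the group $\Aut_{/\R}(\widetilde P,\tilde u)$ of
automorphisms over $(\R,1)$. In the linear case the induced action on $M$ is
the usual action on $K(A)$.
\end{lemma}
\begin{proof}
Let $u,u'$ have positive entries. A pointed map $(\R^r,u)\to(\R^{r'},u')$
consists of multiplicity objects $D_{ij}$ and isomorphisms
$\bigoplus_jD_{ij}^{\oplus u_j}\cong u'_i$. These data have no
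automorphisms. Up to isomorphism they are systems of matrix units $e^j_{ab}$
on $u'$ with $\sum e^j_{aa}=1$, and $D_{ij}$ is recovered as the image of
$e^j_{11}$ on $u'_i$. For $\Vect_F$ they are therefore the unital
homomorphisms of products of matrix algebras. For $\Fin$ they are the unital
homomorphisms of the corresponding inverse monoids that preserve finite
disjoint unions. Composition multiplies the multiplicity objects on both
sides.

The pointed modules $(\R^r,u)$ are compact. Hence the endomorphism monoid of
$(P,u)$ is $\lim_n\colim_{n'}$ of these sets, which is the endomorphism
monoid of $A$ or of $I$. An automorphism of $I$ acts on its idempotents, the
clopen sets, through a homeomorphism. It is conjugation by this
homeomorphism, because $s\in I$ is determined by the map $e\mapsto ses^{-1}$
on idempotents. This proves the unital case. The nonunital case follows by
applying it to the unitalization and its augmentation.

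In the linear case the correspondence is induced by the functor that sends a
unital algebra $B$ to its groupoid of finitely generated projective modules,
pointed by $B$. The group completion of that groupoid is $K(B)$.
\end{proof}

\section{Conventions and the theorems}\label{sec:conventions}

Spaces are Kan complexes. Fibers, limits and colimits are homotopy invariant
unless a strict model is specified. We do not distinguish a connective
spectrum from its infinite loop space. A map is \emph{acyclic} if all its
fibers have the integral homology of a point. Acyclic maps are closed under
composition and base change. An acyclic map of connected spaces is the plus
construction on the kernel of the map of fundamental groups, and that kernel
is perfect \cite{HH}. The notation $X^+$ refers to the maximal perfect
subgroup.

Let $\Aut_K^{\pos}(M)$ be the union of the components of $\Aut_K(M)$ that
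carry $G^+$ onto itself. For $\Aut_K^{\scl}(M)$ we require this of the scale
too. A point of $\Aut_K^{\pos}(M,u)$ includes a path from the image of $u$
to $u$. The subscript in $\Aut_0$ always selects the automorphisms that act
trivially on $G$.

\begin{theorem}[Comparison of classifying spaces]\label{thm:modules}
For every rig space and every simple diagram, group completion induces
acyclic maps
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $B\Aut_\R(P)\to B\Aut_K^{\pos}(M)$;
\item $B\Aut_\R(P,u)\to B\Aut_K^{\pos}(M,u)$, if the diagram is unital;
\item $B\Aut_{/\R}(\widetilde P,\tilde u)\to B\Aut_K^{\scl}(M)$, if it is
nonunital.
\end{enumerate}
\end{theorem}

Lemmas~\ref{lem:simple} and~\ref{lem:units} turn this into the following
statement about discrete groups.

\begin{theorem}[Algebras and tail relations]\label{thm:main}
Let $A$ be a simple ultramatricial algebra over a field $F$, not isomorphic
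to any $M_d(F)$, $1\le d\le\infty$. According as $A$ has a unit or not, the
map
\[
 B\Aut(A)\to B\Aut^{\pos}_{K(F)}\bigl(K(A),[A]\bigr)
 \quad\text{or}\quad
 B\Aut(A)\to B\Aut^{\scl}_{K(F)}\bigl(K(A)\bigr)
\]
is acyclic. The same holds for the tail relation of a simple diagram, with
$\mathbb S$ in place of $K(F)$ and the Moore spectrum of $G$ in place of
$K(A)$.
\end{theorem}

\begin{definition}\label{def:uniform}
An inclusion $Y\subset Y'$ of finite simplicial sets is \emph{chain-null} if
it induces a null-homotopic map of augmented integral chain complexes. A
family of spaces is \emph{uniformly acyclic} if every finite $Y$ has a
chain-null inclusion $Y\subset Y'$ such that every map from $Y$ to a member
of the family extends over $Y'$.
\end{definition}

For empty $Y$, chain-null means that $Y'$ is nonempty. Otherwise it means
that the inclusion is chain homotopic to the constant map at any chosen
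vertex of $Y$. Each member of a uniformly acyclic family is acyclic. Finite
products and sequential colimits of members can be added to the family
without changing $Y'$.

\begin{theorem}[Acyclic intertwining]\label{thm:intertwining}
Let $E=\colim(E_0\to E_1\to\cdots)$ in an $\infty$-category, and assume that
\begin{equation}\label{eq:compact}
 \colim_m\Map(E_n,E_m)\xrightarrow{\ \simeq\ }\Map(E_n,E)
 \qquad\text{for all }n.
\end{equation}
If the spaces $\Map(E_n,E)$ form a uniformly acyclic family, then $B\Aut(E)$
is acyclic.
\end{theorem}

We use two classical theorems. The Kan--Thurston theorem gives, for each
connected space $X$, a discrete group $\Gamma$ and a homology isomorphism
$B\Gamma\to X$ \cite{KT}. The second is the group-completion theorem in its
acyclic form \cite{MS,RW}. Let $N$ be an $E_\infty$-monoid with points
$s_1,s_2,\ldots$. Suppose that, for every $n$, each element of $\pi_0N$ is a
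summand of some $s_n+\cdots+s_{n'}$. Then the natural map
\begin{equation}\label{eq:gc}
 \Tel\bigl(N\xrightarrow{+s_1}N\xrightarrow{+s_2}\cdots\bigr)
 \longrightarrow\Tel(N^{\gp})\simeq N^{\gp}
\end{equation}
is acyclic.

\section{Infinite lax cocycles and acyclic intertwining}\label{sec:intertwining}

Fix a uniformly acyclic family. Call an inclusion of finite simplicial sets
\emph{admissible} if every map from the smaller one to a member of the
family extends over the larger one. Pushouts and composites of admissible
inclusions are admissible.

\begin{lemma}[Enlarging a cover]\label{lem:cover}
Let $X=X_1\cup\cdots\cup X_q$ be a finite simplicial set covered by
simplicial subsets. There is a finite simplicial set
$Z=Z_1\cup\cdots\cup Z_q$ containing $X$, with $Z_v\cap X=X_v$, such that:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $X\to Z$ is zero on reduced homology;
\item for all $v,w$ and all $W\subseteq\{1,\ldots,q\}$, the inclusion
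\[
 Z_v\cap Z_w\cap\Bigl(X\cup\bigcup_{i\in W}Z_i\Bigr)\ \subset\ Z_v\cap Z_w
\]
is admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $Z=X$, and write $Z_S=\bigcap_{v\in S}Z_v$ for nonempty $S$. A
\emph{move of type $S$} chooses an admissible chain-null inclusion
$Z_S\subset Y'$ and glues $Y'$ to $Z$ along $Z_S$. The new simplices are put
in $Z_v$ exactly for $v\in S$.

Perform a sequence of moves in which each type occurs infinitely often. In
the union every $Z_S$ is acyclic, so the union is acyclic by
Mayer--Vietoris. Since $X$ is finite, (a) holds after finitely many moves.
Stop there.

For (b), add the missing simplices to the smaller set in the order of the
moves. A move of type $S$ contributes nothing unless $v,w\in S$ and
$S\cap W=\varnothing$. In that case none of its new simplices is yet
present, while the whole set $Z_S$ along which they were glued is present.
The step is then a pushout of $Z_S\subset Y'$.
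\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intertwining}]
We use repeatedly that a sequence in an $\infty$-category is determined up
to equivalence by the homotopy classes of its consecutive arrows.

\smallskip\noindent\emph{A strict model.}
Pass to presheaves on the full subcategory spanned by the $E_n$. By
\eqref{eq:compact}, the presheaf defined by $E$ is the colimit of the
representable ones. Its endomorphism space is therefore still
$\lim_n\Map(E_n,E)=\Map(E,E)$. So we may work with simplicial presheaves in
the injective model structure. All objects are cofibrant, and sequential
colimits preserve weak equivalences. Write $\Hom$ for the simplicial mapping
complex.

Choose a homology isomorphism $B\Gamma\to B\Aut(E)$ with $\Gamma$ discrete.
By the rectification of diagrams \cite[Proposition~4.2.4.4]{HTT}, it comes
from a strict action of $\Gamma$ on a fibrant model of $E$. Represent the
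sequence $(E_n)$ by maps over $E$, with each $\iota_n:E_n\to E$ a fibration.
Then
\begin{equation}\label{eq:trivial-fibration}
 \colim_m\Hom(E_n,E_m)\longrightarrow\Hom(E_n,E)
\end{equation}
is a filtered colimit of Kan fibrations and a weak equivalence. It is thus a
trivial fibration.

Let $X$ be a finite ordered simplicial complex with a map to $B\Gamma$. It
suffices to prove that $X\to B\Aut(E)$ vanishes on reduced homology. Let
$X_1,\ldots,X_q$ be the closed simplices of $X$, and take $Z$ from
Lemma~\ref{lem:cover} for the family $\Hom(E_n,E)$. We will extend
$X\to B\Aut(E)$ over $Z$ up to homotopy.

Let $\widetilde X\to X$ be the principal $\Gamma$-covering, and choose
sections $s_v$ over the $X_v$. Extend the symbols $X_a$, $Z_a$, $s_a$ to all
$a\ge1$ periodically modulo $q$. On $X_a\cap X_b$ write $s_b=s_ag_{ab}$.
Then $g_{ac}g_{cb}=g_{ab}$ on triple intersections, and $g_{ab}=1$ when
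$a\equiv b\pmod q$.

\smallskip\noindent\emph{The cocycle.}
We construct $n_1<n_2<\cdots$ and, with $D_a=E_{n_a}$ and $j_a=\iota_{n_a}$,
maps
\[
 f_{ab}:Z_a\cap Z_b\longrightarrow\Hom(D_b,D_a)\qquad(b<a)
\]
with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $f_{ac}f_{cb}=f_{ab}$ on $Z_a\cap Z_c\cap Z_b$ for $b<c<a$.
\item $j_af_{ab}=g_{ab}j_b$ on $X_a\cap X_b$.
\item If $a\equiv b\pmod q$, the value of $f_{ab}$ at each vertex of $Z_a$
is homotopic to the structure map $D_b\to D_a$. At each vertex of $X_a$ it
is homotopic to that map over $E$.
\end{enumerate}
Take $n_1=0$, and suppose all data with indices below $a$ are given. First
define maps $h_b:Z_a\cap Z_b\to\Hom(D_b,E)$ by descending induction on
$b<a$. Prescribe
\[
 h_b=g_{ab}j_b\ \text{ on }X_a\cap X_b,\qquad
 h_b=h_cf_{cb}\ \text{ on }Z_a\cap Z_c\cap Z_b\quad(b<c<a).
\]
These prescriptions agree where they overlap. Indeed, for $b<c<c'<a$,
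\[
 h_cf_{cb}=h_{c'}f_{c'c}f_{cb}=h_{c'}f_{c'b},
\]
and over $X$ we have
$h_cf_{cb}=g_{ac}j_cf_{cb}=g_{ac}g_{cb}j_b=g_{ab}j_b$.
Lemma~\ref{lem:cover}(b) extends $h_b$ over $Z_a\cap Z_b$.

A second descending induction lifts each $h_b$ through the trivial fibration
\eqref{eq:trivial-fibration}, subject to $\tilde h_b=\tilde h_cf_{cb}$ on
$Z_a\cap Z_c\cap Z_b$. The same computation shows that these conditions are
compatible. Finitely many simplices and equations are involved. Hence the
lifts are defined, and the equations hold, at one stage $n_a>n_{a-1}$. Put
$f_{ab}=\tilde h_b$. This gives (i) and (ii). The source of
\eqref{eq:trivial-fibration} is connected and its fibers are contractible,
so (iii) holds after increasing $n_a$.

\smallskip\noindent\emph{The limiting family.}
For a $p$-simplex $z$ of $Z$, the set $N_z=\{a:z\in Z_a\}$ is infinite. By
(i) we can form the strict colimit
\[
 \mathcal B(z)=\colim_{a\in N_z}\ \Delta^p\times D_a ,
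\]
with transition maps $(\mathrm{pr}_1,f_{ab}(z))$. For a simplicial operator
$\theta$, the set $N_z$ is cofinal in $N_{\theta^*z}$. So $\theta$ induces a
weak equivalence $\mathcal B(\theta^*z)\to\mathcal B(z)$, and $\mathcal B$
is a functor on the category of simplices of $Z$. At a vertex of $Z_v$,
compute the colimit over the indices $a\equiv v\pmod q$. By (iii) it is
equivalent to $E$. Therefore $\mathcal B$ defines a map $Z\to B\Aut(E)$.

The original map on $X$ is defined by the functor
$z\mapsto\widetilde X_z\times_\Gamma E$, where $\widetilde X_z$ is the set
of lifts of $z$. By (ii), the maps $(t,x)\mapsto[s_a(z),j_a(x)]$ on
$\Delta^p\times D_a$ combine to a natural transformation from
$\mathcal B|_X$ to this functor. The second part of (iii) makes it an
equivalence at each vertex, and hence at each simplex. Thus $X\to B\Aut(E)$
factors through $Z$ up to homotopy. Lemma~\ref{lem:cover}(a) finishes the
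proof.
\end{proof}

\begin{corollary}[Relative form]\label{cor:relative}
Let $E=\colim E_n$ in $\C$ satisfy~\eqref{eq:compact}, and let
$L:\C\to\mathcal D$ preserve this colimit. Let $\Theta$ be a subgroup of
$\pi_0\Aut(LE)$ that contains the image of $\pi_0\Aut(E)$. Suppose that the
fibers of
\[
 \Map(E_n,E)\longrightarrow\Map(LE_n,LE)
\]
over the points $\theta\circ L\iota_n$, for all $n$ and all
$\theta\in\Theta$, form a uniformly acyclic family. Then
$B\Aut(E)\to B\Aut_\Theta(LE)$ is acyclic, where $\Aut_\Theta$ is the union
of the components in $\Theta$.
\end{corollary}
\begin{proof}
Consider the $\infty$-category of pairs $(B,\,LB\to LE)$. The fiber in
question is the groupoid of its objects $(E,\theta)$ with $\theta\in\Theta$
and their equivalences. The object $(E,\theta)$ is the colimit of the
objects $(E_n,\theta L\iota_n)$. The space of maps from
$(E_n,\theta L\iota_n)$ to $(E,\theta')$ is the fiber over
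$\theta'^{-1}\theta L\iota_n$. It is the colimit of the spaces of maps to
the stages of $(E,\theta')$, because fibers commute with sequential
colimits.

All these spaces are nonempty and connected. So we can choose maps
alternately between stages of $(E,\theta)$ and stages of $(E,\id)$. After
enlarging its target, each composite of two consecutive maps is homotopic to
a structure map. The interleaved sequence has both objects as colimits, so
$(E,\theta)\simeq(E,\id)$. The fiber is therefore $B\Aut(E,\id)$, and
Theorem~\ref{thm:intertwining} applies.
\end{proof}

\section{Uniform null-homologies under stabilization}\label{sec:products}

For an $E_\infty$-monoid $N$ and a point $x\in N$, let $\Phi_N(x)$ be the
fiber of $N\to N^{\gp}$ over the image of $x$. This construction is
functorial in $(N,x)$ and preserves finite products and filtered colimits.
Addition gives maps $\Phi_N(x)\times\Phi_N(y)\to\Phi_N(x+y)$. In particular
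a map $f:Y\to\Phi_N(x)$ has translates $f+y:Y\to\Phi_N(x+y)$.

\begin{lemma}\label{lem:products}
For every family of $E_\infty$-monoids, the map
$(\prod_iN_i)^{\gp}\to\prod_iN_i^{\gp}$ is an equivalence.
\end{lemma}
\begin{proof}
Let $C(N)$ be the cofiber spectrum of this map, as a functor of the family
$N=(N_i)$. It is connective, preserves finite products, and vanishes if all
$N_i$ are grouplike. Assume that $\pi_jC=0$ on all families for $j<n$, and
put $t=\pi_nC$. We show that $t=0$.

Let $N'\to N$ be surjective on $\pi_0$ in each coordinate, with \v Cech
nerve $N'_\bullet$. Then $|N'_{i,\bullet}|\simeq N_i$. The product map is
also surjective on $\pi_0$, and its \v Cech nerve is the product of the
\v Cech nerves. So $|\prod_iN'_{i,\bullet}|\simeq\prod_iN_i$. Group
completion preserves realizations. Realization of connective spectra
commutes with products, by its first-quadrant spectral sequence. Hence
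$|C(N'_\bullet)|\simeq C(N)$, and
\begin{equation}\label{eq:coequalizer}
 t(N'\times_NN')\rightrightarrows t(N')\longrightarrow t(N)
\end{equation}
is a coequalizer. In particular $t(N')\to t(N)$ is onto.

Apply this to the difference map $N\times N\to N^{\gp}$. Choose a family $Q$
of free $E_\infty$-monoids on sets, with a map
\[
 (a,b,a',b'):Q\longrightarrow(N\times N)\times_{N^{\gp}}(N\times N)
\]
that is surjective on $\pi_0$. On each generator, $a-b=a'-b'$ in the
Grothendieck group of $\pi_0N_i$. Since $Q$ is free, there is $c:Q\to N$
with $a+b'+c\simeq a'+b+c$. The functor $t$ preserves finite products and
hence sums of maps. Thus $t(a)-t(b)=t(a')-t(b')$. As $t(Q)$ maps onto the
value of $t$ on the fiber product, \eqref{eq:coequalizer} shows that the
surjection
\[
 t(N)\oplus t(N)\longrightarrow t(N),\qquad(x,y)\longmapsto x-y,
\]
factors through $t(N^{\gp})=0$.
\end{proof}

\begin{proposition}\label{prop:stabilization}
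Fix a set of $E_\infty$-monoids. Every finite $Y$ has a chain-null inclusion
$Y\subset Y^\sharp$ with the following property. For each $N$ in the set and
each $f:Y\to\Phi_N(x)$, some translate $f+y$ extends over $Y^\sharp$.
\end{proposition}
\begin{proof}
First consider one map $f:Y\to\Phi_N(x)$, with $N$ arbitrary. The monoid $N$
is a filtered colimit of $E_\infty$-monoids with finitely generated $\pi_0$,
and $(x,f)$ comes from one of them. There we apply~\eqref{eq:gc}, with every
$s_n$ equal to the sum $s$ of the generators. It says that
$\colim_n\Phi(x+ns)$ is acyclic. A null-homotopy on the augmented chains of
$Y$ involves finitely many simplices. So some translate of $f$ extends over
some chain-null inclusion.

Now let $(N_i,x_i,f_i)$ run through all triples in the statement. By
Lemma~\ref{lem:products}, the $f_i$ form one map
\[
 Y\longrightarrow\prod_i\Phi_{N_i}(x_i)\simeq\Phi_{\prod N_i}\bigl((x_i)\bigr).
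\]
Apply the first paragraph to this map and project to the factors.
\end{proof}

\section{Uniform null-homologies under replication}\label{sec:replication}

The maps in a diagram replicate a family. They do not add constant summands,
so Proposition~\ref{prop:stabilization} does not apply to them directly.
Tensor product handles suitably divisible multiplicities. The copies treated
in that way then provide the summand needed for the remainder.

Write $\R_d$ and $K_d$ for the components of rank $d$, and $K_\Q$ for the
rationalization. Put $\Phi(x)=\Phi_\R(x)$, using addition in $\R$.
Multiplication by an integer $t\ge0$ is an endomorphism of the module $\R$,
homotopic to the $t$-fold sum. It carries $f:Y\to\Phi(x)$ to a map
$tf:Y\to\Phi(tx)$.

\begin{lemma}\label{lem:multiplicative}
Let $N=\coprod_{d\ge1}\R_d$ under multiplication. Then $N^{\gp}\to K_\Q$ is
an equivalence onto the components of positive rank.
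\end{lemma}
\begin{proof}
The assertion is clear on $\pi_0$. The identity components are connected
$H$-spaces, so it suffices to compare their homology with field
coefficients. Apply~\eqref{eq:gc} to $N$ and the sequence $2,3,4,\ldots$.
Since $\Tel_nK_{n!}\simeq(K_\Q)_1$, we must show that
$\Tel_n\R_{n!}\to\Tel_nK_{n!}$ is a homology isomorphism.

Fix $d\ge1$, and let $\varepsilon\in H_0(\R_d)$ be the class of a point. For
the additive Pontryagin product, the group-completion theorem gives
$H_*(K)=H_*(\R)[\varepsilon^{-1}]$. For $x\in H_i(\R_d)$ with $i>0$, let
$\lambda_j(x)\in H_i(\R_{jd})$ be obtained by multiplying the factors of the
reduced $j$-fold coproduct of $x$. Expanding the $t$-fold diagonal gives
\[
 t_*x=\sum_{j=1}^{i}\binom tj\varepsilon^{\,t-j}\lambda_j(x)\qquad(t\ge i).
\]
The same formula holds in $H_*(K)$. If $x$ maps to zero there, so does each
$\lambda_j(x)$. These classes are then killed by a power of $\varepsilon$,
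so $t_*x=0$ for large $t$. If $y\in H_i(K_d)$, a power of $\varepsilon$
carries each $\lambda_j(y)$ into the image of $H_*(\R)$. So $t_*y$ lies in
that image for large $t$.
\end{proof}

\begin{lemma}[Replication]\label{lem:replication}
Every finite $Y$ has a chain-null inclusion $Y\subset Y'$ with the following
property. If $x\in\R$ has positive rank and $f:Y\to\Phi(x)$ is any map, then
$tf$ extends over $Y'$ for all sufficiently large $t$.
\end{lemma}
\begin{proof}
We may assume that $Y$ has a vertex $y_0$. Take $Y^\sharp$ from
Proposition~\ref{prop:stabilization} for the additive monoid $\R$ and the
multiplicative monoid $N$ together. Embed $Y$ diagonally in
\[
 Y'=(Y^\sharp\times Y)\cup(\{y_0\}\times Y^\sharp).
\]
By the Eilenberg--Zilber theorem, the diagonal $Y\to Y^\sharp\times Y$ is
chain homotopic to $y\mapsto(y_0,y)$. The latter map is chain-null in
$\{y_0\}\times Y^\sharp$. So $Y\subset Y'$ is chain-null.

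By Lemma~\ref{lem:multiplicative}, $\Phi_N(x)$ is the fiber of $\R\to K_\Q$.
It receives a map from $\Phi(x)$, compatibly with multiplication. By the
choice of $Y^\sharp$, some multiple of $f$ extends over $Y^\sharp$ as a map
into this rational fiber. The map $K\to K_\Q$ becomes an equivalence on the
telescopes for multiplication by $2,3,4,\ldots$. Hence so does the map of
fibers. Since $Y^\sharp$ is finite, a further multiple $qf$, $q\ge1$, has an
extension $h:Y^\sharp\to\Phi(qx)$.

Write $t=aq+b$ with $0\le b<q$, and consider
\[
 Y^\sharp\times Y\longrightarrow\Phi(tx),\qquad
 (y,y')\longmapsto a\,h(y)+b\,f(y').
\]
On the diagonal this is $tf$. On $\{y_0\}\times Y$ it is $bf$ plus a
constant point of $\Phi(aqx)$. Up to an equivalence of the target, that is
the translate of $bf$ by the underlying point of $\R$, whose rank is at
least $a$. Some translate of $bf$ extends over $Y^\sharp$. As
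$\pi_0\R=\mathbb N_0$, all translates of larger rank extend too. There are
finitely many values of $b$. So for large $t$ the displayed map extends over
$Y'$.
\end{proof}

Call $p\in P$ \emph{full} if it is represented at all large levels by
vectors with positive entries. In a simple diagram every point with nonzero
class is full.

\begin{proposition}\label{prop:uniform}
The spaces $\Phi_P(p)$, where $P$ comes from a diffuse diagram and $p$ is
full, form a uniformly acyclic family.
\end{proposition}
\begin{proof}
Take $Y'$ from Lemma~\ref{lem:replication}. Up to homotopy, a map
$Y\to\Phi_P(p)$ comes from a map $(f_j):Y\to\prod_j\Phi(x_j)$ at a finite
level, with all $x_j$ of positive rank. Its image at a later level has
coordinates $\sum_jt_{ij}f_j$, where $(t_{ij})$ is the product of the
intervening matrices. At a sufficiently late level every nonzero $t_{ij}$ is
so large that $t_{ij}f_j$ extends over $Y'$. The other terms are constant.
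Add the extensions.
\end{proof}

\section{The comparison theorem}\label{sec:comparison}

\subsection{Simple diagrams}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
\emph{The module.}
Apply Corollary~\ref{cor:relative} to group completion, with $E_n=\R^{r_n}$
and $\Theta=\pi_0\Aut_K^{\pos}(M)$. The map on mapping spaces is
$P^{r_n}\to M^{r_n}$. The generators of $E_n$ have nonzero classes in $G^+$,
and so do their images under $\Theta$. The relevant fibers are thus finite
products of spaces $\Phi_P(p)$ with $p$ full.
Proposition~\ref{prop:uniform} gives (a).

\smallskip\noindent\emph{The unital case.}
Let $P_{>0}$ and $M_{>0}$ be the unions of the components in
$G^+\setminus\{0\}$. In the composite
\[
 P_{>0}/\!/\Aut_\R(P)\longrightarrow M_{>0}/\!/\Aut_\R(P)
 \longrightarrow M_{>0}/\!/\Aut_K^{\pos}(M),
\]
the first map has the acyclic fibers $\Phi_P(p)$. The second is a base
change of (a). The restriction of the composite to the components of $u$ is
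the map in (b).

\smallskip\noindent\emph{The nonunital case.}
Use modules augmented over $\R$ and over $K$, with $E_n=\R^{r_n}\oplus\R$.
Put $\widetilde M=\widetilde P^{\gp}$. Denote the fibers of the
augmentations over $0$ and $1$ by subscripts. Then $\widetilde P_0=P$ and
$\widetilde M_0=M$, and the map on mapping spaces out of $E_n$ is
\[
 P^{r_n}\times\widetilde P_1\longrightarrow M^{r_n}\times\widetilde M_1 .
\]
Push out the inclusions $\R^{r_n}\to E_n$ along $\R^{r_n}\to P$. This writes
$\widetilde P$ as the colimit of copies of $P\oplus\R$ under the maps
$(p,t)\mapsto(p+tw_n,t)$. Hence
\[
 \widetilde P_1=\colim\bigl(P\xrightarrow{+w_0}P\xrightarrow{+w_1}\cdots\bigr),
\]
and likewise for $\widetilde M_1$. Infinitely many $w_n$ are nonzero. So
every nonempty fiber of $\widetilde P_1\to\widetilde M_1$ is a sequential
colimit of spaces $\Phi_P(p)$ with $p$ full.

Let $\Theta$ consist of the classes of automorphisms of $\widetilde M$ over
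$K$ that preserve $G^+$ and the image of $\pi_0\widetilde P_1$.
Corollary~\ref{cor:relative} shows that
$B\Aut_{/\R}(\widetilde P)\to B\Aut_\Theta(\widetilde M)$ is acyclic. Repeat
the argument of the unital case with $\widetilde P_1$ and the components of
its image in $\widetilde M_1$. We obtain an acyclic map
\[
 B\Aut_{/\R}(\widetilde P,\tilde u)\longrightarrow
 B\Aut_\Theta(\widetilde M,\tilde u).
\]
The point $\tilde u$ splits the augmentation. Automorphisms of
$\widetilde M$ over and under $K$ are therefore automorphisms of $M$. The
image of $\pi_0\widetilde P_1$ is $\tilde u-\bigcup_n(u_n-G^+)$. An order
automorphism of $G$ preserves $\bigcup_n(u_n-G^+)$ exactly when it preserves
the scale. So the target is $B\Aut_K^{\scl}(M)$.
\end{proof}

\begin{remark}
Finite matrix algebras have to be excluded. For $A=M_2(\mathbb F_3)$ the
group $\Aut(A)\cong\Sigma_4$ has $3$-torsion in its homology. The homotopy
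groups of the target are the finite $2$-groups $K_i(\mathbb F_3;\Z/2)$.
\end{remark}

\subsection{Ideals and ground rings}

For $p\in G^+$ let $J_p$ be the set of elements of $G^+$ dominated by a
multiple of $p$. These principal ideals form a poset. For such an ideal $J$,
let $P_J\subset P$ be the union of the components in $J$, and put
$M_J=P_J^{\gp}$. The resulting diagram $M_\bullet$ of $K$-modules is
$K$-theory filtered by ideals.

\begin{theorem}\label{thm:ideals}
For a unital diffuse diagram, $B\Aut_0(P,u)\to B\Aut_0(M_\bullet,u)$ is
acyclic.
\end{theorem}
\begin{proof}
The poset has the largest element $J_u=G^+$, and each $P_J\to P$ is an
inclusion of components. So the automorphisms of the diagram $P_\bullet$ are
the automorphisms of $P$ that preserve every $J$. Let $E_n(J)$ be the
preimage of $P_J$ in $\R^{r_n}$. Then $P_\bullet=\colim E_n$. If
$p_1,\ldots,p_{r_n}$ are the classes of the generators, $E_n$ is the sum of
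the free diagrams generated by $\R$ at the ideals $J_{p_j}$. Thus
\[
 \Map(E_n,P_\bullet)=\prod_jP_{J_{p_j}},\qquad
 \Map(E_n^{\gp},M_\bullet)=\prod_jM_{J_{p_j}}.
\]
Let $\Theta$ consist of the classes that carry $J\subset\pi_0M_J$ onto
itself for every $J$. Such a class sends a generator of $J$ to a generator
$p$ of $J$. The vertices in the support of $p$, from some level on, form a
diffuse diagram with module $P_J$, and $p$ is full in it.
Proposition~\ref{prop:uniform} and Corollary~\ref{cor:relative} show that
$B\Aut(P_\bullet)\to B\Aut_\Theta(M_\bullet)$ is acyclic. Pull back to the
covering on which the action on $G$ is trivial. Finally add the point $u$ as
in the unital case above, using that $\Phi_P(u)$ is acyclic.
\end{proof}

\begin{remark}[Commutative ground rings]\label{rem:rings}
Let $R\ne0$ be a commutative ring and $\R=\coprod_dBGL_d(R)$. Then
$\pi_iK=K_i(R)$ for $i\ge1$. The proof of Lemma~\ref{lem:units} identifies
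pointed maps of finite stages with the unital homomorphisms whose
multiplicity modules are free. Two of these with the same ranks are
conjugate. So for a unital diagram, $\Aut_0(P,u)$ is the group of
automorphisms of the $R$-algebra $A$ that agree on each $A_n$ with an inner
automorphism. Theorems~\ref{thm:modules} and~\ref{thm:ideals} compute the
plus construction of this group, with no finiteness condition on $R$.
\end{remark}

\section{Homotopy groups, higher twists, and flat bundles}\label{sec:twists}

In this section $(K,\mathcal A)$ is either $(K(F),A)$ or $(\mathbb S,T)$,
for a simple diagram. Put $H=G/\Z u$ in the unital case and $H=G$ otherwise.

\begin{proposition}\label{prop:homotopy}
The commutator subgroup of $\Aut_0(\mathcal A)$ is perfect, and
\[
 \Aut_0(\mathcal A)^{\mathrm{ab}}\cong\Ext(H,G\otimes\pi_1K).
\]
For $i\ge2$ there is an exact sequence
\[
 0\to\Ext(H,G\otimes\pi_iK)\to\pi_iB\Aut_0(\mathcal A)^+
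  \to\Hom(H,G\otimes\pi_{i-1}K)\to0 .
\]
\end{proposition}
\begin{proof}
Let $\pi:M\to C$ be the cofiber of $u:K\to M$ in the unital case, and the
identity otherwise. The assignment $a\mapsto1+a\pi$ identifies $\Map(C,M)$
with the space of endomorphisms of $(M,u)$, or of $M$. The telescope for $M$
presents $C$ as the cofiber of a map $L_1\to L_0$ of free $K$-modules. On
$\pi_0$ this map is a free resolution of $H$. For $j\ge0$ we obtain
\[
 0\to\Ext(H,\pi_{j+1}M)\to\pi_j\Map(C,M)\to\Hom(H,\pi_jM)\to0 .
\]
The components acting trivially on $G$ form the Ext term for $j=0$, and they
consist of equivalences. Their composition law is $(a,b)\mapsto a+b+a\pi b$.
The map $b$ factors through $\Sigma L_1$. The map $a\pi$ vanishes on
$\pi_*M$, which is generated by $\pi_0M$ over $\pi_*K$. So $a\pi b=0$, and
the component group is the abelian group $\Ext(H,\pi_1M)$.

Pull back the acyclic map of Theorem~\ref{thm:main} to the covering on which
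the action on $G$ is trivial. The kernel on fundamental groups is perfect
and the quotient is abelian. That kernel is therefore the commutator
subgroup, and the target is the plus construction.
\end{proof}

\begin{example}[A sign for Cantor set homeomorphisms]
Let $T$ come from a unital simple diagram. Since $\pi_1\mathbb S=\Z/2$, the
abelianization of $\Aut_0(T)$ is $\Ext(H,G/2G)\cong\Hom(H[2],G/2G)$. The
group $H[2]$ has order two if $u\in2G$ and vanishes otherwise. So the
abelianization is $G/2G$ if $u\in2G$. In all other cases $\Aut_0(T)$ is
perfect.
\end{example}

Fix $l\ge2$ and $k\ge1$ coprime to $l$. Consider diagrams with $r_n=1$ and
$m_n=(l)$. Then $G=\Z[1/l]$ and $M=K[1/l]$, and evaluation at $1$ identifies
$\Map_K(M,M)$ with $K[1/l]$. The choice $u_n=kl^n$ gives the algebra $D_F$
and a relation $T_{k,l}$. The choice $u_n=(n+1)l^n$ gives
$M_{l^\infty}(F)\otimes M_\infty(F)$ and a relation $T_{\infty,l}$. Write
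$SL_1$ for the identity component of $GL_1$. Let $\Out(T_{1,l})$ be the
quotient of $\Aut(T_{1,l})$ by the full group $\bigcup_n\Sigma_{l^n}$.

\begin{corollary}[Higher twists]\label{cor:twists}
There are equivalences
\begin{align*}
 B\Aut\bigl(M_{l^\infty}(F)\otimes M_\infty(F)\bigr)^+
   &\simeq BGL_1^{\pos}\bigl(K(F)[1/l]\bigr),\\
 B\Aut(T_{\infty,l})^+&\simeq BGL_1^{\pos}\bigl(\mathbb S[1/l]\bigr),\\
 B\Out(T_{1,l})^+&\simeq BSL_1\bigl(\mathbb S[1/l]\bigr)=BSG[1/l].
\end{align*}
\end{corollary}
\begin{proof}
In the first two cases the scale is all of $G^+$, and
Theorem~\ref{thm:main} applies. The targets have abelian fundamental groups.
For the third, take $\R=\Fin$ and forget the point $u=1$. This gives a fiber
sequence
\[
 B\Bigl(\bigcup_n\Sigma_{l^n}\Bigr)\longrightarrow B\Aut(T_{1,l})
 \longrightarrow B\Aut_0(P).
\]
In Lemma~\ref{lem:units}, a permutation of the point $u$ acts on matrix
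units by conjugation. So the first map is induced by the inclusion of the
full group, and $\Aut_0(P)\simeq\Out(T_{1,l})$. Apply
Theorem~\ref{thm:modules}(a).
\end{proof}

Put $U=SL_1(K[1/l])$, and let $Y_k$ be the component of rank $k$ in
$K[1/l]$.

\begin{corollary}[Sections of prescribed rank]\label{cor:rank}
For $\mathcal A=D_F$ and for $\mathcal A=T_{k,l}$,
\[
 B\Aut(\mathcal A)^+\simeq Y_k/\!/U,\qquad
 \pi_iB\Aut(\mathcal A)^+\cong\pi_i(K/k)\quad(i\ge1).
\]
In particular $\Aut(M_{l^\infty}(F))$ and $\Aut(T_{1,l})$ are acyclic
groups.
\end{corollary}
\begin{proof}
A unit of $\Z[1/l]$ that fixes $k$ equals $1$. So
$\Aut(\mathcal A)=\Aut_0(\mathcal A)$, and the target in
Theorem~\ref{thm:main} is $Y_k/\!/U$. Its loop space is the fiber of
multiplication by $k$ on $K[1/l]$. Finally $K[1/l]/k\simeq K/k$, because
$(k,l)=1$.
\end{proof}

Ershov's theorems identify $Y_k/\!/U$ with the nerve of the category of
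unital embeddings of the algebras $M_{kl^n}(F)$ when $K=K(F)$
\cite[Theorem~10.1]{E2}, and with the nerve of his permutation category
$\mathcal P_{k,l}$ when $K=\mathbb S$ \cite[Theorem~18.2]{E1}. Both nerves
are thus plus constructions of automorphism groups, which restores all three
terms of~\eqref{eq:Ershov}.

\begin{corollary}[Flat models for UHF bundles]\label{cor:flat}
There is an acyclic map
\[
 B\Aut(D_{\mathbb C})\longrightarrow B\Aut(M_k\otimes\overline M_{l^\infty}),
\]
where the first group is discrete and the second has the point-norm
topology. Hence, for every $M_k\otimes\overline M_{l^\infty}$-bundle over a
connected CW complex $X$, there is an acyclic map $X'\to X$ such that the
class of the pullback is the image of a homomorphism
$\pi_1X'\to\Aut(D_{\mathbb C})$.
\end{corollary}
\begin{proof}
Giving the groups $GL_d(\mathbb C)$ their usual topology defines a map of
ring spectra $K(\mathbb C)\to ku$. By Suslin's theorem it is an equivalence
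modulo $k$ \cite{Suslin}. By the description of the loop space in
Corollary~\ref{cor:rank}, it induces an equivalence on $Y_k/\!/U$. This
space is the same for $ku$ and for $KU$. Now use~\eqref{eq:Ershov}. For the
last assertion, pull the acyclic map back to $X$.
\end{proof}

The map in this corollary is defined through $K$-theory, since an algebra
automorphism of $D_{\mathbb C}$ need not be bounded.

\begin{corollary}[Integral twists]\label{cor:integral}
Let $\mathcal A$ come from the unital Fibonacci diagram, with
$m_n=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and
$u_0=(1,1)$. Then $\Aut(\mathcal A)$ is perfect, and
\[
 \pi_iB\Aut(\mathcal A)^+\cong\pi_{i-1}K\oplus\pi_{i-1}K\qquad(i\ge2).
\]
The space $BSL_1(K)$ is a retract of $B\Aut(\mathcal A)^+$. For the tail
relation this retract is $BSG$.
\end{corollary}
\begin{proof}
The matrices are invertible over $\Z$, so $G=\Z^2$ and $M=K^2$. The vector
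$u$ is primitive, so $H=\Z$. The ordered group $G$ embeds densely in
$\mathbb R$, and an order automorphism is multiplication by a real number.
If it fixes $u$, it is the identity. Proposition~\ref{prop:homotopy} now
gives perfectness and the homotopy groups. Taking the cofiber of $u$ defines
a map $B\Aut_0(M,u)\to BSL_1(K)$. It has the section $L\mapsto K\oplus L$,
pointed by the unit of the first summand.
\end{proof}

\paragraph{Remaining questions.}
The proof uses that a map from a finite stage into the limit factors exactly
through a finite stage. In a $C^*$-completion this holds only after a small
perturbation, so the discrete homology of the automorphism group of an AF
$C^*$-algebra is not computed here. Theorem~\ref{thm:ideals} leaves out
diagrams with bounded multiplicities, where the unstable homology of linear
and symmetric groups can enter. Finally, Corollary~\ref{cor:integral}
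obtains the integral twist space only as a retract. It would be interesting
to find an algebraic counterpart of the Jiang--Su algebra that yields this
space exactly.

\end{document}
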